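\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\theoremstyle{plain}
\newtheorem{thm}{\bfseries Theorem}
\newtheorem{lem}{\bfseries Lemma}
\newtheorem{prop}{\bfseries Proposition}
\newtheorem{defn}{\bfseries Definition}
\theoremstyle{remark}
\newtheorem{rem}{\bfseries Remark}
\def\SX{{\mathsf X}}
\def\SY{{\mathsf Y}}
\def\SZ{{\mathsf Z}}
\def\SL{{\mathsf L}}
\def\SM{{\mathsf M}}
\def\SH{{\mathsf H}}
\def\CT{{\mathcal T}}
\def\CK{{\mathcal K}}
\def\CC{{\mathcal C}}
\def\CA{{\mathcal A}}
\def\ve{\varepsilon}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\val}{val}
\newcommand{\dil}[1]{\left\langle #1 \right\rangle_{\!q}}
\begin{document}

\begin{center}
{\bf\Large\sc
Rational products and linear relations\\ of quantum dilogarithms}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
\noindent
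We determine when a finite product of quantum dilogarithms of $q$--commuting monomials, with arbitrary complex coefficients, is a rational function. This yields a complete set of relations, additive as well as multiplicative, between quantum dilogarithms over the skew field of rational functions. The proof rests on a theory of divisors for that skew field. We also exhibit an irrational product whose square is rational.
\end{abstract}

\section{Introduction. Main results.}

Let $q$ be a nonzero complex number which is not a root of unity. The {\em quantum exponential}, or quantum dilogarithm,
\begin{equation}\label{exp}
 \dil{x}=\sum_{n\geq0}\frac{(-x)^n}{(1-q)\ldots(1-q^n)}
 =\exp\sum_{n\geq1}\frac{(-x)^n}{n(1-q^n)}\,,
\end{equation}
satisfies a difference equation and distribution relations,
\begin{align}
\label{diff} \dil{qx}&=(1+x)\dil{x}\,,\\
\label{dist} \dil{-(-x)^n}&=\prod_{\omega^n=1}\ \prod_{j=0}^{n-1}\dil{\omega p^jx}\,,
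 \qquad p^n=q\,.
\end{align}
More relations appear when the arguments do not commute. For $\SY\SX=q\,\SX\SY$ one has Sch\"utzenberger's identity \cite{Sch} and the pentagon identity \cite{FK},
\begin{equation}\label{pent}
 \dil{\SX}\dil{\SY}=\dil{\SX+\SY}\,,\qquad
 \dil{\SY}\dil{\SX}=\dil{\SX}\dil{\SX\SY}\dil{\SY}\,.
\end{equation}
If in addition $\SX\SZ=q\,\SZ\SX$ and $\SZ\SY=q\,\SY\SZ$, then
\begin{equation}\label{44}
 \dil{\SX}\dil{\SX\SY}\dil{\SZ}\dil{\SY}=\dil{\SZ}\dil{\SZ\SX}\dil{\SY}\dil{\SX}\,.
\end{equation}
Bytsko and Volkov \cite{BV} used the tetrahedron equation to extend (\ref{44}) to an infinite hierarchy. Our aim is to describe {\em all} polynomial relations between quantum exponentials of monomials, with rational functions admitted as coefficients.
\vspace{2mm}

Let $\SX_1,\ldots,\SX_m$ be indeterminates any two of which commute up to an integer power of $q$. A {\em monomial} is an element $c\,\SX_1^{n_1}\ldots\SX_m^{n_m}$ with $c\in{\mathbb C}^*$ and $n_i\in{\mathbb Z}$. Its degree is $\sum n_i$, and it is {\em primitive} if $\gcd(n_1,\ldots,n_m)=1$. For two monomials we define the integer $(u,v)$ by $uv=q^{(u,v)}vu$.

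The monomials span the quantum torus $\CT$. Let $\CK$ be its skew field of fractions, whose elements will be called {\em rational}, and let $\widehat\CK$ be the completion of $\CK$ with respect to the degree. If $y$ is a monomial of positive degree, then $\dil{y}\in\widehat\CK$, and
\begin{equation}\label{conj}
 v\,\dil{y}=\dil{q^{(v,y)}y}\,v
\end{equation}
for every monomial $v$. By (\ref{diff}) and (\ref{conj}), conjugation by $\dil{y}$ preserves $\CK$. By a {\em product} we will mean an expression
\begin{equation}\label{word}
 \Phi=\dil{y_1}^{\ve_1}\ldots\dil{y_L}^{\ve_L}\,,\qquad \ve_t=\pm1\,,
\end{equation}
where the $y_t$ are primitive monomials of positive degree. In view of (\ref{dist}), primitivity is no restriction.

We first recall the known source of identities. Write $[a]_+=\max(a,0)$.

\begin{defn}\label{period}
The quiver of a finite family of monomials $(u_i)_{i\in I}$ has the vertex set $I$ and the signed incidence matrix $(u_i,u_j)$. Give ${\mathbb Z}^I$ the skew form with $(e_i,e_j)=(u_i,u_j)$. Start with $c_i=e_i$ and perform, for $k=k_1,\ldots,k_L$ in turn, the substitution
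\[
 c_k\to-c_k\,,\qquad c_i\to c_i+[\sigma(c_i,c_k)]_+\,c_k\quad(i\neq k)\,,
\]
where $\sigma$ is the common sign of the nonzero coordinates of $c_k$. The sequence $k_1,\ldots,k_L$ is a {\em period} of the quiver if the result is a permutation of the $e_i$.
\end{defn}

The sign $\sigma$ exists, and this is the usual notion of a period in cluster algebras \cite[Propositions 2.2 and 2.4]{KN}.

The monomials themselves can be mutated at any vertex $k$ with $\deg u_k\neq0$. Let $\ve$ be the sign of $\deg u_k$. The mutation is
\begin{equation}\label{mut}
 u_k\to q\,u_k^{-1}\,,\qquad u_i\to q^{-a(b+1)/2}\,u_i\,u_k^{a}\quad(i\neq k)\,,
\end{equation}
where $b=(u_i,u_k)$ and $a=[\ve b]_+$, so that $a(b+1)$ is even. The {\em factor} of this mutation is $\dil{u_k}$ if $\ve=1$, and $\dil{q\,u_k^{-1}}^{-1}$ if $\ve=-1$. The next statement is a form of the identities of Keller \cite{Ke} and Kashaev--Nakanishi \cite{KN}. We deduce it from their results in Appendix~A.1.

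\begin{prop}\label{known}
If $k_1,\ldots,k_L$ is a period and the successive mutations (\ref{mut}) at these vertices are defined, then their factors, multiplied from left to right, give $1$.
\end{prop}

We call these equalities {\em cluster identities}. To go in the opposite direction, we attach a quiver and a sequence of its vertices to an arbitrary product. A {\em label} is a primitive monomial taken modulo integer powers of $q$; equality of labels is denoted by $\equiv$. Given (\ref{word}), put
\begin{equation}\label{tau}
 z_t=y_t^{\ve_t}\,,\qquad \tau_t(u)=u\,y_t^{\,\ve_t[(u,y_t)]_+}\,.
\end{equation}
Each $\tau_t$ is a permutation of the set of labels which fixes $z_t^{\pm1}$.

\begin{defn}\label{lift}
Begin with no vertices and do the following for $t=1,\ldots,L$.
\begin{itemize}
\item If some vertices carry the label $z_t$, let $k_t$ be the one among them which was chosen most recently. Otherwise create a vertex $k_t=t$ with the label $z_t$.
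\item Change the label of $k_t$ to $z_t^{-1}$, and apply $\tau_t$ to all other labels.
\end{itemize}
Let $I$ be the set of created vertices. The quiver $Q_\Phi$ is the quiver of the family $u_i=\tau_1^{-1}\ldots\tau_{i-1}^{-1}(z_i)$, $i\in I$.
\end{defn}

For example, move all the factors in (\ref{44}) to the left hand side. The resulting product has $(u_1,u_2,u_3)\equiv(\SX,\SY,\SZ)$, its quiver is an oriented triangle, and its sequence is $1,2,3,1,2,1,3,2$.

Our main result is a criterion of rationality.

\begin{thm}\label{main}
For any product (\ref{word}), the following are equivalent.
\begin{itemize}
\item[\rm(a)] $\Phi$ is rational.
\item[\rm(b)] The sequence $k_1,\ldots,k_L$ is a period of $Q_\Phi$.
\item[\rm(c)] There are integers $s_1,\ldots,s_L$ such that
\begin{equation}\label{shifted}
 \dil{q^{s_1}y_1}^{\ve_1}\ldots\dil{q^{s_L}y_L}^{\ve_L}=1\,.
\end{equation}
\end{itemize}
When they hold, the $s_t$ can be chosen so that (\ref{shifted}) is a cluster identity.
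\end{thm}

Nothing is assumed about the coefficients of the $y_t$. They may involve roots of unity and fractional powers of $q$, and they may satisfy any algebraic relations. Because Theorem~\ref{main} detects all rational products, and not only those equal to $1$, it also governs sums of products.

\begin{thm}\label{all}
Let $\CA\subset\widehat\CK$ be the algebra generated by $\CK$ and the elements $\dil{y}^{\pm1}$, where $y$ runs over the monomials of positive degree.
\begin{itemize}
\item Products no two of which have a rational ratio are left linearly independent over $\CK$.
\item Relations (\ref{diff}), (\ref{dist}), (\ref{conj}) and the cluster identities form a complete set of defining relations of $\CA$ over $\CK$.
\end{itemize}
\end{thm}

\begin{rem}
Condition (b) involves no expansion in series. When it holds, (\ref{mut}) gives the $s_t$, and then (\ref{diff}) and (\ref{conj}) give the rational function $\Phi$. To test an equality $\sum r_i\Phi_i=0$ with $r_i\in\CK$, one collects the products with rational ratios and checks that each collected coefficient vanishes in $\CK$. If $q$ and all the scalars are algebraic numbers, this is an algorithm which decides every identity in $\CA$.
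\end{rem}

Two examples show that rational factors bring in new phenomena, already in two variables.

\begin{thm}\label{examples}
Let $\SY\SX=q\,\SX\SY$ and $p^2=q$.
\begin{itemize}
\item The product
\begin{equation}\label{twelve}
\begin{aligned}
 \Phi={}&\dil{-p\SX}\dil{q\SY}^{-1}\dil{-p\SX}^{-1}\,\dil{p\SX}\dil{-q\SY}\dil{p\SX}^{-1}\\
 &\times\dil{-\SX}\dil{-q\SY}^{-1}\dil{-q\SX}^{-1}\,\dil{q\SX}\dil{q\SY}\dil{\SX}^{-1}
\end{aligned}
\end{equation}
is not rational, but
\begin{equation}\label{root}
 \Phi^2=\bigl((1-\SX)^2+\SY\bigr)^{-1}\bigl((1+\SX)^2+\SY\bigr)\,.
\end{equation}
\item Put $\SL_i=\dil{qa_i\SX}\dil{qb_i\SY}\dil{b_i\SY}^{-1}\dil{a_i\SX}^{-1}$. The identity
\begin{equation}\label{pencil}
 \SL_1\,\SL_2^{-1}\,\SL_3=\SL_3\,\SL_2^{-1}\,\SL_1
\end{equation}
holds if and only if the three points $(a_i,b_i)\in({\mathbb C}^*)^2$ are collinear. For some collinear triples it cannot be derived by group operations from (\ref{dist}) and the cluster identities, even if more indeterminates are adjoined.
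\end{itemize}
\end{thm}

For a single indeterminate, Theorem~\ref{main} is the familiar rule that $\prod\dil{c_tx}^{\ve_t}$ is rational exactly when the $\ve_t$ sum to zero on each coset of $q^{\mathbb Z}$. For the classical dilogarithm, the functional equations with rational arguments were described by Wojtkowiak \cite{Wo} and de~Jeu \cite{dJ}. The closest predecessor of our result is Blanc's presentation of the group generated by $SL(2,{\mathbb Z})$ and a mutation of the plane \cite{Bl}, which concerns $q=1$ and two variables. The quantum results of \cite{FG,Ke,KN}, surveyed in \cite{Na}, lead from periods to identities. We do not classify the periods themselves. They are not always composed of squares and pentagons; see \cite{KY}.

The guide for our proof is the description of classical mutations by blowing up and contracting divisors \cite{Bl,GHK}. It cannot be applied directly, since $q$ is a fixed number and there is no limit $q\to1$ to take. We construct substitutes for these divisors in $\CK$ itself. They are homomorphisms $\CK^*\to{\mathbb Z}$ defined by Jordan--H\"older multiplicities. The local invariants that enter their construction are of the kind used for difference equations in \cite{AB} and related to noncommutative surfaces in \cite{Ra}.

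Section~2.1 introduces the divisors of $\CT$. Section~2.2 adds the divisors hidden at infinity and describes how a quantum exponential moves them. Section~2.3 compares this motion with the recursion for $F$--polynomials, and Section~2.4 proves the three theorems. The auxiliary statements are proved in the Appendix.

\section{Main technical ingredients}

In Sections~2.1--2.3 we assume that the form $(\cdot\,,\cdot)$ on the lattice of exponents is unimodular. Then $\CT$ is a simple noetherian domain, and the center of $\CK$ is ${\mathbb C}$. Modules are left modules, and Ore sets are two--sided.

\subsection{Prime divisors of a quantum torus}

Let $u$ be a primitive monomial. Choose a monomial $x$ with $xu=q\,ux$. Let $\CT_u$ be the span of the monomials commuting with $u$, and let $E_u$ be its skew field of fractions. Then
\[
 \CT=\bigoplus_{n\in{\mathbb Z}}\CT_u\,x^n\ \subset\ B_u=\bigoplus_{n\in{\mathbb Z}}E_u\,x^n\,,
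\]
and $B_u$ is a principal ideal domain and an Ore localization of $\CT$. The lowest power of $x$ defines a valuation $\nu_u$ of $\CK$, with $\nu_u(v)=(v,u)$ on monomials. For a finitely generated torsion $\CT$--module $M$, put $\rk_uM=\dim_{E_u}(B_u\otimes_\CT M)$.

We neglect the modules of ``codimension two'' in the standard way, cf.~\cite{CSS}.

\begin{defn}
Let $\CT'$ be $\CT$ or an Ore localization of it. A finitely generated torsion $\CT'$--module is {\em negligible} if none of its submodules has a nonzero homomorphism to $\CK/\CT'$. Let $\CC(\CT')$ be the quotient of the category of finitely generated torsion modules by the negligible ones. A {\em prime divisor} is an isomorphism class of simple objects of $\CC(\CT)$.
\end{defn}

\begin{lem}\label{div}
Every object of $\CC(\CT)$ has finite length. The multiplicity of a prime divisor $D$ in $\CT/\CT f$ extends to a homomorphism $\ord_D:\CK^*\to{\mathbb Z}$, and
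\begin{equation}\label{width}
 -\nu_u(f)-\nu_{u^{-1}}(f)=\sum_D\rk_u(D)\,\ord_D(f)\,.
\end{equation}
For a primitive monomial $y$, the module $\delta_y=\CT/\CT(1+y)$ is a prime divisor, and $\delta_y=\delta_{qy}=\delta_{y^{-1}}$.
\end{lem}

For a primitive monomial $y$, let $\alpha_y$ be the automorphism of $\CK$ which fixes $E_y$ and sends each monomial $x$ with $(x,y)=1$ to $(1+y)^{-1}x$. If $\deg y>0$, then $\alpha_y(f)=\dil{y}f\dil{y}^{-1}$.

\begin{lem}\label{move}
For $\alpha=\alpha_y^{\pm1}$ there is a permutation $D\to\alpha_*D$ of the prime divisors other than $\delta_y$ such that $\ord_{\alpha_*D}\circ\,\alpha=\ord_D$.
\end{lem}

\subsection{Hidden divisors}

The homomorphism $\ord_{\delta_y}\circ\,\alpha_y$ does not vanish on monomials, so it belongs to no prime divisor. We therefore need a larger supply of homomorphisms.

Fix $u$ and $x$ as above. The elements $\pi_k=1+q^ku$, $k\in{\mathbb Z}$, are central in $\CT_u$, and each $\CT_u/\pi_k\CT_u$ is a domain. Let $o_k$ be the $\pi_k$--adic valuation of $E_u$. Put
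\[
 R=\{g\in E_u\ |\ o_k(g)\geq0\ \text{for all }k\}\,,\qquad
 A=\bigoplus_{n\in{\mathbb Z}}R\,x^n\,,\qquad \widehat A=R((x))\,.
\]

\begin{defn}
A {\em hidden divisor} is a symbol $[u,j]$, where $u$ is a label and $j\geq1$. Let $h_{u,j}(M)$ be the length over $R$ of the cokernel of $(1+u)^j$ acting on $\widehat A\otimes_\CT M$. We set
\begin{equation}\label{hidden}
 \ord_{[u,j]}(f)=j\,\nu_u(f)+\sum_D h_{u,j}(D)\,\ord_D(f)\,,
\end{equation}
the sum being over the prime divisors. We also write $[u,0]=\delta_u$ and $[u,-j]=[u^{-1},j]$.
\end{defn}

\begin{lem}\label{values}
The number $h_{u,j}(M)$ is finite and depends only on $j$, the label $u$, and the isomorphism class of $M$ in $\CC(\CT)$. For $j\geq1$, a monomial $v$, and a primitive monomial $y$, we have
\begin{equation}\label{val}
 \ord_{[u,j]}(v)=j\,(v,u)\,,\qquad
 \ord_{[u,j]}(1+y)=\begin{cases}1&\text{if }y\equiv u^{\pm1},\\
 -j\,[(u,y)]_+&\text{otherwise.}\end{cases}
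\end{equation}
\end{lem}

The key fact is that the enlarged family is stable under the $\alpha_y^{\pm1}$, and that the action is governed by the maps (\ref{tau}).

\begin{thm}\label{action}
Let $y$ be a primitive monomial and $\ve=\pm1$. Put $\alpha=\alpha_y^\ve$, $z=y^\ve$, and $\tau(u)=u\,y^{\,\ve[(u,y)]_+}$. Then $\nu_u\circ\alpha=\nu_{\tau(u)}$ for every label $u$, and
\begin{align}
\label{act1} \ord_{[z,j]}\circ\,\alpha&=\ord_{[z,j-1]}&&\text{for all }j\in{\mathbb Z}\,,\\
\label{act2} \ord_{[u,j]}\circ\,\alpha&=\ord_{[\tau(u),j]}&&\text{for }u\not\equiv z^{\pm1},\ j\geq1\,.
\end{align}
\end{thm}

\subsection{Stacks and $F$--polynomials}

Fix a product (\ref{word}). Let $\Phi_t$ be the product of its first $t$ factors, and put $\hat y_t=\Phi_{t-1}\,y_t\,\Phi_{t-1}^{-1}\in\CK$. We regard all the vertices of $Q_\Phi$ as present from the start, with the labels $u_i(0)=u_i$. Let $u_i(t)$ be their labels after $t$ steps.

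Arrange the vertices with a common label in a {\em stack}. Those already chosen come first, the most recent one on top. The others follow in increasing order. Let $j_i(t)\geq1$ be the position of $i$ in its stack. By Definition~\ref{lift}, step $t$ moves the top vertex of the stack $z_t$ to the top of the stack $z_t^{-1}$. Every other stack $u$ is merely renamed $\tau_t(u)$.

Let $D$ be a prime divisor. Applying Lemma~\ref{move} and Theorem~\ref{action} repeatedly, we obtain prime or hidden divisors $D=D(0),D(1),\ldots,D(L)$ such that
\begin{equation}\label{track}
 \ord_{D(t)}(f)=\ord_D\bigl(\Phi_t\,f\,\Phi_t^{-1}\bigr)\,.
\end{equation}
Put $m^D_i(t)=1$ if $D(t)=[u_i(t),j]$ with $j\geq j_i(t)$, and $m_i^D(t)=0$ otherwise.

For a homomorphism $w:\CK^*\to{\mathbb Z}$, define integers $W_i(t)$ by $W_i(0)=0$, by $W_i(t)=W_i(t-1)$ for $i\neq k_t$, and by
\begin{equation}\label{rec}
 W_{k_t}(t-1)+W_{k_t}(t)=w(1+\hat y_t)+\sum_{i\in I}\bigl[(u_i(t-1),y_t)\bigr]_+W_i(t-1)\,.
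\end{equation}

\begin{lem}\label{stack}
If $w=\ord_D$, then $W_i(t)=m_i^D(t)$.
\end{lem}

By unimodularity, there is a primitive monomial $u_0$ with $(v,u_0)=\deg v$ for all monomials $v$.

\begin{lem}\label{close}
Let $w=-\nu_{u_0}-\nu_{u_0^{-1}}$. If $W_i(L)=0$ for all $i$, then $k_1,\ldots,k_L$ is a period of $Q_\Phi$.
\end{lem}

\subsection{Proofs of Theorems~\ref{main}--\ref{examples}}

{\bf Proof of Theorem~\ref{main}.}\ Modulo powers of $q$, the rule (\ref{mut}) is the relabelling in Definition~\ref{lift}. So the mutations of $(u_i)$ at $k_1,\ldots,k_L$ are defined, and their factors have the form $\dil{q^{s_t}y_t}^{\ve_t}$. Hence (b) implies (c), with a cluster identity, by Proposition~\ref{known}. Next, (c) implies (a), because $\dil{q^sy}\in\CK^*\dil{y}$ and the quantum exponentials normalize $\CK$.

Assume (a). Adjoin mutually commuting indeterminates $\SX'_1,\ldots,\SX'_m$ with $(\SX'_i,\SX_j)=\delta_{ij}$. This makes the form unimodular, preserves (a), and does not affect (b).

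Let $D$ be a prime divisor. Since $\Phi\in\CK^*$, formula (\ref{track}) gives $\ord_{D(L)}=\ord_D$. This homomorphism vanishes on monomials, so $D(L)$ is not hidden, by (\ref{val}). Thus $m_i^D(L)=0$ for all $i$ and $D$.

The solution of (\ref{rec}) depends linearly on the numbers $w(1+\hat y_t)$. By (\ref{width}) and Lemma~\ref{stack}, the solution for $w=-\nu_{u_0}-\nu_{u_0^{-1}}$ is the finite sum
\[
 W_i(t)=\sum_D\rk_{u_0}(D)\,m_i^D(t)\,.
\]
It vanishes at $t=L$, and Lemma~\ref{close} yields (b).
\qed\vspace{2mm}

\noindent{\bf Proof of Theorem~\ref{all}.}\ By Theorem~\ref{main}, adjoining indeterminates does not change the rationality of a product. So, in proving the first part, we may assume that the form is unimodular. An element of $\widehat\CK$ commuting with $\CK$ is then a constant, because its homogeneous components lie in the center of $\CK$.

Take a shortest nontrivial linear relation. Multiplying it on the left by a rational function and on the right by a product, we bring it to the form $1+\sum r_i\Phi_i=0$. Its commutator with $f\in\CK$ is the shorter relation
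\[
 \sum\bigl(fr_i-r_i\,\Phi_if\Phi_i^{-1}\bigr)\Phi_i=0\,.
\]
Hence each $r_i\Phi_i$ commutes with $\CK$ and is a constant. So $\Phi_i$ is rational, a contradiction.

Now let $\CA'$ be the algebra obtained by adjoining to $\CK$ invertible symbols $\dil{y}$ subject to the listed relations. By (\ref{diff}) and (\ref{conj}), the symbols normalize $\CK$. By (\ref{dist}), the words (\ref{word}) span $\CA'$ over $\CK$. If a word is rational in $\CA$, then it lies in $\CK^*$ already in $\CA'$, by (\ref{diff}) and the cluster identity (\ref{shifted}). Thus $\CA'$ is spanned by words whose images have pairwise irrational ratios. By the first part, the surjection $\CA'\to\CA$ is injective.
\qed\vspace{2mm}

\noindent{\bf Proof of Theorem~\ref{examples}.}\\
$\bullet$\ Put $\SH(\SY)=\SX+\SX^{-1}(1+\SY)$ and $\SM(a,\SY)=\dil{qa^{-1}\SX}\dil{q\SY}\dil{a\SX}^{-1}$. Conjugation by the three factors of $\SM(a,\SY)$, starting from the right one, gives
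\[
 \SH(\SY)\ \to\ \SX+\SX^{-1}(1+\SY)+a\SY\ \to\ \SX(1+q\SY)+\SX^{-1}+a\SY\ \to\ \SX+\SX^{-1}+a\SY\,.
\]
The result does not change under $(a,\SY)\to(-a,-\SY)$. Therefore the product (\ref{twelve}), which is
\[
 \Phi=\SM(-p,\SY)^{-1}\,\SM(p,-\SY)\,\SM(-1,-\SY)^{-1}\,\SM(1,\SY)\,,
\]
commutes with $\SH=\SH(\SY)$. So does the r.h.s. of (\ref{root}), which equals $(\SH-2)^{-1}(\SH+2)$.

Both sides of (\ref{root}) are power series in $\SX$ and $\SY$, and both equal $(1+\SX)^2/(1-\SX)^2$ at $\SY=0$. If they were different, the lowest term $g(\SX)\SY^n$ of their difference would have $n>0$ and would commute with $\SX+\SX^{-1}$. This is impossible, so (\ref{root}) holds.

Over the principal ideal domain $B={\mathbb C}(\SX)[\SY^{\pm1}]$, the two modules $B/B((1\pm\SX)^2+\SY)$ are simple. An isomorphism between them would give $(1+\SX)^2/(1-\SX)^2=g(q\SX)/g(\SX)$ with rational $g$. But the orders of the l.h.s. at the points of $q^{\mathbb Z}$ sum to $-2$, and those of the r.h.s. sum to $0$. So the multiplicity of $B/B((1+\SX)^2+\SY)$ defines a homomorphism $\CK^*\to{\mathbb Z}$ which takes the value $1$ on $\Phi^2$. Hence $\Phi\notin\CK$.

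\noindent$\bullet$\ By (\ref{diff}) and (\ref{pent}), $\SL_i=1+a_i\SX+b_i\SY$. The quadratic part of the difference of the two sides of (\ref{pencil}) is $[\SL_1-\SL_2,\SL_3-\SL_2]$, which vanishes only for collinear points. For collinear points, either $\SL_1=\SL_3$ or $\SL_2=c\,\SL_1+(1-c)\SL_3$. In the latter case both $\SL_1^{-1}\SL_2\SL_3^{-1}$ and $\SL_3^{-1}\SL_2\SL_1^{-1}$ equal $c\,\SL_3^{-1}+(1-c)\SL_1^{-1}$.

Let $\chi$ be a group endomorphism of ${\mathbb C}^*$ which fixes $q$ and all roots of unity. Applied to the coefficients of monomials, it preserves the set of cluster identities and the set of relations (\ref{dist}). Hence it preserves their group--theoretic consequences.

Take the points $(s,s+1)$, $(s+2,s+3)$, $(s+4,s+5)$, with $s$ transcendental over ${\mathbb Q}(q)$. Their six coordinates and $q$ are multiplicatively independent. Since ${\mathbb C}^*$ is divisible, some $\chi$ fixes the first five coordinates and squares the last one. It turns (\ref{pencil}) into a false identity.
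\qed

\appendix
\section{Appendix}

\subsection{Proof of Proposition~\ref{known}}

Suppose first that $q^{1/2}$ is an indeterminate and that the $\SY_i=q^{-1/2}u_i$ are independent generators of a quantum torus, graded by the given integers $\deg u_i$. They form a quantum $y$--seed in the sense of \cite{KN}, with $b_{ki}=(u_i,u_k)$. The parameter of \cite{KN} is our $q^{1/2}$, and the function $\Psi(x)$ used there is $\dil{q^{1/2}x}$.

By \cite[Proposition 2.6]{KN}, the period survives if we add vertices so as to make the matrix nondegenerate. By \cite[Proposition 3.4]{KN}, which is based on \cite{FG}, the quantum $y$--variables at the end of the period are a permutation of the $\SY_i$.

By \cite[Proposition 3.1]{KN}, for {\em either} sign $\ve$ a quantum mutation is the composition of a monomial transformation and of conjugation by $\Psi(\SY_k^\ve)^\ve$. In terms of the $u_i$, these are (\ref{mut}) and conjugation by its factor. So the final quantum $y$--variables are $q^{-1/2}\,\Theta\,u'_i\,\Theta^{-1}$, where $\Theta$ is the product of the factors and the $u_i'$ are the final monomials.

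Since $\Theta$ equals $1$ plus terms of positive degree, comparison of the lowest terms shows that the $u_i'$ are a permutation of the $u_i$. It follows that $\Theta$ commutes with every generator. By nondegeneracy, $\Theta=1$.

This identity has finitely many terms in each degree, with coefficients in ${\mathbb Z}[q^{\pm1/2},(1-q^n)^{-1}:n\geq1]$. We may therefore substitute in it the given number $q$ and the given monomials.
\qed

\subsection{Proofs of the statements of Section~2.1}

A module is negligible exactly when it has no nonzero map to the injective hull of $\CK/\CT'$. So the negligible modules are closed under subquotients and extensions, and $\CC(\CT')$ is defined. Equivalently, the annihilator $J$ of each element has the property
\begin{equation}\label{dense}
 f\in\CK,\quad Jf\subset\CT'\quad\Longrightarrow\quad f\in\CT'\,.
\end{equation}

Localization at an Ore set $S$ takes negligible $\CT$--modules to negligible modules. Indeed, let $J\subset\CT$ satisfy (\ref{dense}) for $\CT$, and let $Jf\subset S^{-1}\CT$. As $J$ is finitely generated, $Jfs\subset\CT$ for some $s\in S$, whence $fs\in\CT$. Over the principal ideal domain $B_u$, only the unit ideal satisfies (\ref{dense}). Thus $\rk_u$ is an additive function on $\CC(\CT)$.
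\vspace{2mm}

\noindent{\bf Proof of Lemma~\ref{div}.}\ Take monomials $v_1,\ldots,v_m$ whose exponents form a basis of the lattice. We claim that $\bigcap_iB_{v_i}=\CT$. Conjugations by the $v_i$ commute, preserve this intersection, and are diagonalizable on it with eigenvalues in $q^{\mathbb Z}$. A joint eigenvector is a monomial times a central element of $\CK$, hence a monomial. This proves the claim.

A module $M$ which is not negligible has a subquotient $(\CT f+\CT)/\CT$ with $f\notin\CT$. By the claim, $\sum_i\rk_{v_i}M>0$. Consequently $\sum_i\rk_{v_i}$ bounds the length in $\CC(\CT)$.

The exact sequence $0\to\CT/\CT f\to\CT/\CT fg\to\CT/\CT g\to0$ shows that $\ord_D$ is additive on $\CT\setminus\{0\}$, so it extends to fractions. For $f\in\CT$, both sides of (\ref{width}) equal $\dim_{E_u}B_u/B_uf$.

Choose the basis so that $(y,v_1)=1$ and $(y,v_i)=0$ for $i>1$. Then $\sum_i\rk_{v_i}\delta_y=1$, so $\delta_y$ is simple. Finally, $1+qy$ is conjugate to $1+y$ by a monomial, and $1+y^{-1}=y^{-1}(1+y)$.
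\qed\vspace{2mm}

\noindent{\bf Proof of Lemma~\ref{move}.}\ Let $S$ be the Ore set generated by the $1+q^ky$, $k\in{\mathbb Z}$, and put $\CT_S=S^{-1}\CT$. Localization is an exact functor $\CC(\CT)\to\CC(\CT_S)$. It kills $\delta_y$, and every object is isomorphic to one in its image.

Represent a prime divisor $D$ by a submodule $M\subset\CK/\CT$. No nonzero submodule of $M$ is negligible, and every proper quotient of $M$ is. If $M$ has $S$--torsion, then it has a nonzero element killed by some $1+q^ky$, so $D=\delta_y$.

Otherwise $M\subset S^{-1}M\subset\CK/\CT_S$, and every nonzero $\CT$--submodule of $S^{-1}M$ meets $M$. Hence $S^{-1}M$ is simple in $\CC(\CT_S)$. If two such modules $S^{-1}M$ and $S^{-1}M'$ are isomorphic in $\CC(\CT_S)$, they have isomorphic nonzero submodules. Then so do $M$ and $M'$, which thus represent the same divisor.

Therefore the prime divisors $D\neq\delta_y$ correspond bijectively to the simple objects of $\CC(\CT_S)$, and $\ord_D(f)$ is the multiplicity of $S^{-1}D$ in $\CT_S/\CT_Sf$. Now $\alpha$ is an automorphism of $\CT_S$. Define $\alpha_*$ on $\CT_S$--modules by letting $f$ act as $\alpha^{-1}(f)$. Then $\alpha_*(\CT_S/\CT_Sf)\cong\CT_S/\CT_S\,\alpha(f)$, and the induced permutation of simple objects is the required one.
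\qed

\subsection{Proofs of the statements of Section~2.2}

Write $\pi=\pi_0$, and note that $x\pi_k=\pi_{k+1}x$. Each nonzero element of $R$ is a unit times a product of the $\pi_k$, which are central in $R$ and pairwise comaximal. So a torsion $R$--module is the direct sum of its $\pi_k$--primary parts.

Cancelling common factors $\pi_k$ in a fraction, we see that $R$ is the Ore localization of $\CT_u$ at the elements divisible by no $\pi_k$. This set is stable under conjugation by $x$, so $A$ is an Ore localization of $\CT$.

The module $A/A\pi=\bigoplus_n x^n(R/\pi R)$ is simple, because $R/\pi R$ is a skew field and $u$ acts on the $n$th summand by $-q^{-n}$. Every $A$--module with nonzero $R$--torsion contains a copy of it.
\vspace{2mm}

\noindent{\bf Proof of Lemma~\ref{values}.}\ If $M$ is negligible, then $B_u\otimes M=0$, so $A\otimes M$ is $R$--torsion. It is also negligible over $A$, whereas $A/A\pi$ is not. Hence $A\otimes M=0$.

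The ring $A^+=\bigoplus_{n\geq0}Rx^n$ is noetherian. So is the Rees ring of its ideal $xA^+=A^+x$, being a skew polynomial ring over $A^+$. Thus the Artin--Rees lemma holds, and $x$--adic completion of finitely generated $A^+$--modules is exact and is given by tensoring with $R[[x]]$. It follows that $M\to\widehat M=\widehat A\otimes_\CT M$ is an exact functor on $\CC(\CT)$.

Put $N=A\otimes M$, and let $N_0$ be a finitely generated $A^+$--submodule which generates $N$. Then $\widehat M=\varprojlim N/x^nN_0$. Each generator of $N_0$ is killed by an element of $A^+$ with nonzero constant term, so $N_0/xN_0$ has finite length over $R$. Hence only finitely many of the layers $x^nN_0/x^{n+1}N_0$, $n\in{\mathbb Z}$, have a nonzero $\pi$--primary part. We obtain a decomposition of $R$--modules
\begin{equation}\label{P}
 \widehat M=P(M)\oplus M'\,,
\end{equation}
where $\pi$ is bijective on $M'$, and $P(M)$ is the $\pi$--primary part of $N/x^nN_0$ for any large $n$. The module $P(M)$ has finite length, the functor $P$ is exact, and $h_{u,j}(M)$ is the length of $P(M)/\pi^jP(M)$.

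The rings $R$, $A$, $\widehat A$ do not depend on the choice of $x$. Multiplication by $x$ shows that $h_{qu,j}=h_{u,j}$.

The description of $A/A\pi$ gives $P(\delta_u)=R/\pi R$, so $h_{u,j}(\delta_u)=1$. If $y\not\equiv u^{\pm1}$, then $1+y$ is invertible in $\widehat A$. For $(y,u)\neq0$ its inverse is a geometric series. For $(y,u)=0$ it is a unit of $R$, since $y$ is primitive and so no $\pi_k$ divides $1+y$. Thus $\widehat A\otimes\delta_y=0$. Formulas (\ref{val}) now follow from (\ref{hidden}).
\qed\vspace{2mm}

\noindent{\bf Proof of Theorem~\ref{action}.}\\
$\bullet$\ We begin with (\ref{act2}). Let $u\not\equiv y^{\pm1}$, so that $\CT_S\subset\widehat A$ and $\widehat A\otimes\delta_y=0$. Whenever $\alpha$ extends to an automorphism of $\widehat A$, we have $\widehat A\otimes\alpha_*D\cong\alpha_*(\widehat A\otimes D)$ for all prime divisors $D\neq\delta_y$.

If $(y,u)>0$, then the series $\dil{y}$ converges in $\widehat A$, and $\alpha$ extends to an inner automorphism. If $(y,u)=0$, then $\alpha$ preserves $S^{-1}\CT_u$ and fixes each $\pi_k$, so it preserves $R$. It also multiplies $x$ by a unit of $R$. Hence it extends to an automorphism of $\widehat A$ which preserves $R$ and fixes $\pi$.

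In both cases $\nu_u\circ\alpha=\nu_u$ and $h_{u,j}(\alpha_*D)=h_{u,j}(D)$, while $h_{u,j}(\delta_y)=0$. By Lemma~\ref{move}, $\ord_{[u,j]}\circ\,\alpha=\ord_{[u,j]}$. This is (\ref{act2}), since $\tau(u)=u$.

Let $(y,u)<0$. The automorphisms $\alpha_y$ and $\alpha_{qy^{-1}}$ commute. Their product $\beta$ fixes $E_y$ and sends each monomial $v$ with $(v,y)=1$ to $y^{-1}v$. So $\beta$ is an automorphism of $\CT$ which permutes the monomials, and $\beta(u)\equiv u\,y^{-(u,y)}$. We have $\alpha=\alpha_{qy^{-1}}^{-\ve}\circ\beta^\ve$, and the first factor falls under the case already treated. By transport of structure,
\[
 \ord_{[u,j]}\circ\,\alpha=\ord_{[u,j]}\circ\,\beta^\ve=\ord_{[\beta^{-\ve}(u),j]}=\ord_{[\tau(u),j]}\,,
\]
and likewise $\nu_u\circ\alpha=\nu_{\tau(u)}$. For $u\equiv y^{\pm1}$ the equality $\nu_u\circ\alpha=\nu_u$ is clear.

\noindent$\bullet$\ To prove (\ref{act1}), take $u=y$. We first compute $P(D)$ for a prime divisor $D\neq\delta_u$. Represent $D$ by a module $M$ as in the proof of Lemma~\ref{move}. Since $A$ kills the proper quotients of $M$, the module $N=A\otimes M$ is either zero, or simple and contains $M$. It has no $R$--torsion, for otherwise $N\cong A/A\pi$ and $M$ would be $S$--torsion. So $N$ lies in the space $V=B_u\otimes M$, of dimension $r=\rk_uD$ over $E_u$.

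Let $O\subset E_u$ be the valuation ring of $o_0$. Take a finitely generated $R$--submodule $\Lambda\subset V$ which spans $V$. Any two such submodules, in particular $\Lambda$ and $x\Lambda$, agree after localization at all but finitely many $\pi_k$. Hence the $O$--lattices $Ox^n\Lambda$ stabilize as $n\to\pm\infty$, and their limits $\Lambda_\pm$ do not depend on $\Lambda$. By the elementary divisor theorem for $O$, there are a basis $f_1,\ldots,f_r$ of $V$ and integers $n_i=n_i(D)$, unique up to order, with
\[
 \Lambda_-=\bigoplus_iO f_i\,,\qquad \Lambda_+=\bigoplus_iO\,\pi^{n_i}f_i\,.
\]

Now choose $\Lambda\subset N$ so that it generates $N$ over $A$. Clearly $ON\supset\Lambda_++\Lambda_-$. The elements $f\in N$ such that $x^nf\in\Lambda_++\Lambda_-$ for all $n$ form an $A$--submodule. Any $f\in\Lambda$ satisfies all but finitely many of these conditions, and it satisfies them all after multiplication by a suitable product of the $\pi_k$. By simplicity, the submodule is all of $N$. Thus $ON=\Lambda_++\Lambda_-$.

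For $N_0=A^+\Lambda$ we have $Ox^nN_0=\Lambda_+$ when $n$ is large. So (\ref{P}) gives
\begin{equation}\label{PD}
 P(D)\cong(\Lambda_++\Lambda_-)/\Lambda_+\,,\qquad
 h_{u,j}(D)=\sum_i\bigl([n_i]_+-[n_i-j]_+\bigr)\,.
\end{equation}

For a nonzero $f\in B_u$ with lowest coefficient $g\in E_u$, put $\lambda(f)=\sum_ko_k(g)$. This extends to a homomorphism $\CK^*\to{\mathbb Z}$. Let $f\in\CT$ and $\nu_u(f)=0$. For $M=\CT/\CT f$ we can take $N_0=A^+/A^+f$, whose layers are the modules $R/R\,x^ngx^{-n}$. Hence $P(M)$ has length $\lambda(f)$. By exactness of $P$,
\begin{equation}\label{lambda}
 \lambda(f)=\ord_{\delta_u}(f)+\sum_{D\neq\delta_u}\ord_D(f)\sum_i[n_i(D)]_+\,.
\end{equation}
Both sides are homomorphisms vanishing on monomials, so (\ref{lambda}) holds on $\CK^*$. Together with (\ref{hidden}) and (\ref{PD}), it gives, for $j\geq0$,
\begin{equation}\label{uniform}
 \ord_{[u,j]}(f)=\lambda(f)+j\,\nu_u(f)-\sum_{D\neq\delta_u}\ord_D(f)\sum_i[n_i(D)-j]_+\,.
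\end{equation}

This formula holds for negative $j$ too. Indeed, passing from $u$ to $u^{-1}$ replaces $x$ by $x^{-1}$, $n_i$ by $-n_i$, and $\lambda$ by its analogue $\lambda'$ for the highest coefficient. By (\ref{lambda}) and (\ref{width}),
\[
 \lambda'+j\,\nu_{u^{-1}}=\lambda-j\,\nu_u-\sum_{D\neq\delta_u}\ord_D\cdot\sum_i(n_i+j)\,.
\]
Since $(n+j)+[-n-j]_+=[n+j]_+$, formula (\ref{uniform}) for $[u^{-1},j]$ turns into (\ref{uniform}) for $[u,-j]$.

Finally, let $\alpha=\alpha_u$. Then $\lambda\circ\alpha=\lambda-\nu_u$. The module $B_u\otimes\alpha_*D$ is $V$ with $x$ acting as $\pi x$. For $n>0$ we have
\[
 (\pi x)^n=\pi_0\ldots\pi_{n-1}\,x^n\,,\qquad(\pi x)^{-n}=(\pi_{-1}\ldots\pi_{-n})^{-1}x^{-n}\,.
\]
So $\Lambda_+$ is multiplied by $\pi$, and $\Lambda_-$ is unchanged. That is, $n_i(\alpha_*D)=n_i(D)+1$. Substituting in (\ref{uniform}), we get $\ord_{[u,j]}\circ\,\alpha=\ord_{[u,j-1]}$. This is (\ref{act1}) for $\ve=1$. The case $\ve=-1$ follows by inverting $\alpha$.
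\qed

\subsection{Proofs of the statements of Section~2.3}

{\bf Proof of Lemma~\ref{stack}.}\ We check that $m^D$ satisfies the recursion. At the same time we show by induction that, if $D(t)$ is a hidden divisor $[u,j]$, then the stack $u$ has at least $j$ vertices. Put $k=k_t$. By (\ref{track}), $\ord_D(1+\hat y_t)=\ord_{D(t-1)}(1+y_t)$. There are three cases.

If $D(t-1)$ is a prime divisor other than $\delta_{y_t}$, then $D(t)$ is prime, and all the terms vanish.

Suppose that $D(t-1)=[z_t,j]$ with $j\in{\mathbb Z}$, so that $D(t)=[z_t,j-1]$. The divisor is displaced in the same way as the vertices $i\neq k$ of the stacks $z_t^{\pm1}$. So their $m_i^D$ do not change, and the bound on the stack persists. The pair $(m_k^D(t-1),m_k^D(t))$ equals $(1,0)$ if $j\geq1$, and $(0,1)$ if $j\leq0$. On the r.h.s. of (\ref{rec}), the first term is $1$. The sum is $0$, because only the labels $z_t^{\pm1}$ can contribute.

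Suppose that $D(t-1)=[u,j]$ with $j\geq1$ and $u\not\equiv z_t^{\pm1}$. The divisor is renamed together with its stack. So no $m_i^D$ changes, and $m_k^D=0$. Exactly $j$ vertices have $m_i^D=1$, all with the label $u$. The sum in (\ref{rec}) is therefore $j[(u,y_t)]_+$, and it cancels the first term by (\ref{val}).
\qed\vspace{2mm}

\noindent{\bf Proof of Lemma~\ref{close}.}\ The matrices $b_{ij}(t)=(u_j(t),u_i(t))$ are related by matrix mutations at $k_1,\ldots,k_L$. Let $Y_i(t)$ and $F_i(t)$ be the corresponding classical $y$--variables and $F$--polynomials \cite{FZ}, in commuting variables $\eta_i=Y_i(0)$.

Write $k=k_t$ and $\ve=\ve_t$. Quantities without a prime will refer to time $t-1$, and those with a prime to time $t$. Then $Y_k'=Y_k^{-1}$, and for $i\neq k$ we have $F_i'=F_i$ and
\begin{equation}\label{Y}
 Y_i'=Y_i\,Y_k^{[\ve b_{ki}]_+}\,(1+Y_k^\ve)^{-b_{ki}}\,.
\end{equation}
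By \cite[Propositions 3.13 and 5.1]{FZ}, there is a Laurent monomial $\mu_t$ in the $\eta_i$ such that
\begin{equation}\label{F}
 F_k\,F_k'=\mu_t\,(1+Y_k^\ve)\prod_iF_i^{[\ve b_{ki}]_+}\,.
\end{equation}
Note that $\ve b_{ki}=(u_i(t-1),y_t)$.

For $a\in{\mathbb R}^I$, let $\val_a$ be the valuation which assigns to a polynomial in the $\eta_i$ the minimum of $a$ on its Newton polytope. The $Y_i$ are subtraction--free, so $\val_a(1+Y_k^\ve)=\min(0,\ve\val_aY_k)$. Put $d=(\deg u_i)_{i\in I}$ and
\[
 \nu_t^\pm(f)=\nu_{u_0^{\pm1}}\bigl(\Phi_t\,f\,\Phi_t^{-1}\bigr)\,.
\]
By Theorem~\ref{action}, each $\nu_t^\pm$ is of the form $\nu_u$. Hence $\nu_{t-1}^\pm(1+q^ly_t)=\min(0,\nu^\pm_{t-1}(y_t))$ for all $l$, and for a monomial $v$ we have
\[
 \nu_t^\pm(v)=\nu_{t-1}^\pm(v)-\ve\,(v,y_t)\min\bigl(0,\nu^\pm_{t-1}(y_t)\bigr)\,.
\]
Comparing with (\ref{Y}), we find by induction that $\val_{\pm d}Y_i(t)=\nu_t^\pm(u_i(t))$. Therefore
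\[
 w(1+\hat y_t)=-\val_d(1+Y_k^\ve)-\val_{-d}(1+Y_k^\ve)\,.
\]
Applying $-\val_d-\val_{-d}$ to (\ref{F}), we obtain the recursion (\ref{rec}). So $W_i(t)$ is the difference between the maximum and the minimum of $d$ on the Newton polytope of $F_i(t)$. By the hypothesis, $d$ is constant on the Newton polytope of $F_i(L)$.

On the other hand, $\nu_t^+=\nu_{u_0}$, since $\Phi_t$ equals $1$ plus terms of positive degree. Thus $\val_d(Y_k^\ve)=\deg y_t>0$ at every step, and so $\val_a(1+Y_k^\ve)=0$ for all $a$ near $d$. By (\ref{F}) and induction, $\val_aF_i(L)$ is a linear function of $a$ near $d$. This means that $d$ attains its minimum at a single vertex of the polytope. The polytope is therefore a point. As $F$--polynomials have constant term $1$ \cite{DWZ}, we get $F_i(L)=1$ for all $i$.

In the cluster algebra with principal coefficients, the final cluster thus consists of Laurent monomials in the initial cluster. Their exponents form the matrix $G$ of $g$--vectors. By \cite{NZ}, $G^{-1}$ is the transpose of the matrix $C$ formed by the final vectors $c_i$ of Definition~\ref{period}.

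Every cluster variable is a Laurent polynomial in each cluster adjacent to the initial one, and the exchange binomials are not units. So $G$ has no negative entries. The same argument, with the two clusters interchanged, applies to $G^{-1}$. Two mutually inverse matrices with non--negative integer entries are permutation matrices. Hence $C$ is a permutation matrix, and the sequence is a period.
\qed

\end{document}
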